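\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{THM}{Theorem}[section]
\newtheorem{COR}[THM]{Corollary}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRP}[THM]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\title{Monotonicity for excited random walk\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dimension $d\ge 2$ the speed of excited random walk is a strictly increasing function of the excitement parameter $\beta\in[0,1]$. The main step is a comparison principle for arbitrary cookie environments, which we obtain by writing the exit law of a cookie walk as a mixture of exit laws of Markov chains.
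\end{abstract}

\section{Introduction}
\label{sec-intro}

\emph{Excited random walk} (ERW), introduced by Benjamini and Wilson \cite{BW03}, is the nearest-neighbour walk on $\Z^d$ whose step has law
\begin{equation}
\label{pbeta}
p_\beta(e)=\frac{1+\beta\, e\cdot e_1}{2d},\qquad |e|=1,
\end{equation}
when it leaves a site for the first time, and law $p_0$ otherwise. Here $e_1,\dots,e_d$ are the coordinate vectors. For $d\ge2$ and $\beta\in(0,1]$ the walk is ballistic \cite{BW03,Kozm03,Kozm05}, and it satisfies a strong law of large numbers and a central limit theorem \cite{BR07}. See \cite{MPRV12} for extensions and \cite{KZ13} for a survey. We write $\theta(\beta,d)$ for the speed, that is, the first coordinate of the limiting velocity.

A basic question is whether more excitement makes the walk faster. In one dimension, such questions can be answered by induction or coupling, also when there are many excitations per site \cite{Zern05,HS12,Pet13,Hol15}. For $d\ge2$ no monotone coupling is known. Van der Hofstad and Holmes \cite{HH10} used a lace expansion to prove that $\theta(\cdot,d)$ is strictly increasing on $[0,1]$ when $d\ge9$, and near $0$ when $d=8$. Their method was applied to other high-dimensional models in \cite{Hol12,HSun12}, and Pham \cite{Pha15} obtained similar results using cut times. Pham also showed that $\theta(\cdot,d)$ is smooth on $(0,1)$ for all $d\ge2$, and treated walks with a large number of excitations per site when $d\ge4$ \cite{Pha19}. All of these multidimensional monotonicity proofs are perturbative: they split the derivative of the speed into a main term and an error, and need the error to be small.

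Here we prove monotonicity for all $d\ge2$ and all $\beta$. We write the derivative as a sum over the steps of the walk, and show that every term of the sum is non-negative, whatever the history of the walk.

\subsection{Main results}
\label{sec-results}

\begin{THM}[Monotonicity in all dimensions]
\label{thm:main}
Let $d\ge2$. Then $\beta\mapsto\theta(\beta,d)$ is strictly increasing on $[0,1]$. Moreover, for each $\eps>0$ there is $c=c(\eps,d)>0$ such that
\[
\theta(\beta',d)-\theta(\beta,d)\ge c\,(\beta'-\beta)\qquad\text{whenever }\eps\le\beta<\beta'\le1 .
\]
\end{THM}

In particular the derivative is positive throughout $(0,1)$. The constant cannot be independent of $\eps$ when $d=2$, since the derivative at $0$ then vanishes \cite{Pha19}.

The method applies to a much larger class of walks, for which we need some notation. Let $d\ge1$, and let $\mu_0,\mu_1$ be any two finitely supported probability measures on $\Z^d$, with means $m_0,m_1$. For $a\in[0,1]$ put $\mu_a=(1-a)\mu_0+a\mu_1$. A \emph{cookie environment} is a function $\alpha:\Z^d\times\{1,2,\dots\}\to[0,1]$, and $\alpha(x,\cdot)$ is the \emph{stack} at $x$. The \emph{cookie walk} $(\omega_n)_{n\ge0}$ takes a step with law $\mu_{\alpha(x,i)}$ on its $i$th visit to $x$. More precisely, let
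\[
L_n(x)=\#\{0\le j<n:\omega_j=x\},\qquad \alpha_n(x,i)=\alpha(x,L_n(x)+i),\qquad A_n=\alpha_n(\omega_n,1),
\]
so that $\alpha_n$ is the environment left at time $n$ and $A_n$ is the cookie eaten at time $n$. Given $\mc F_n=\sigma(\omega_0,\dots,\omega_n)$, the step $\omega_{n+1}-\omega_n$ has law $\mu_{A_n}$. We write $\mQ^\alpha_x$ and $\mE^\alpha_x$ for the law and expectation when $\omega_0=x$. The pair $(\alpha_n,\omega_n)$ is a Markov chain, and $\alpha_{n+1}$ is $\mc F_n$-measurable.

The choice $(\mu_0,\mu_1)=(p_0,p_1)$ gives multi-excited random walk with non-negative drifts, and ERW is the case $\alpha(x,\cdot)=(\beta,0,0,\dots)$. The choice $(\mu_0,\mu_1)=(p_{-1},p_1)$ allows drifts of both signs. For these two choices we call $x\cdot e_1$ the \emph{level} of $x$, and set $T_k=\inf\{n\ge0:\omega_n\cdot e_1=k\}$.

\begin{THM}[Comparison principle]
\label{thm:comparison}
Let $d\ge1$, $s\in(0,1)$ and $x\in\Z^d$, and let $\alpha,\alpha'$ be cookie environments with $\alpha\le\alpha'$ pointwise.
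\begin{enumerate}
\item[(a)] For every $\ell\in\R^d$ with $(m_1-m_0)\cdot\ell\ge0$,
\begin{equation}
\label{abel}
\sum_{n\ge0}s^n\,\mE^\alpha_x[\omega_n\cdot\ell]\le\sum_{n\ge0}s^n\,\mE^{\alpha'}_x[\omega_n\cdot\ell].
\end{equation}
\item[(b)] If $(\mu_0,\mu_1)=(p_{-1},p_1)$, then for all integers $j<x\cdot e_1<k$,
\[
\mE^\alpha_x[s^{T_k};\,T_k<T_j]\le\mE^{\alpha'}_x[s^{T_k};\,T_k<T_j].
\]
\end{enumerate}
\end{THM}

No ellipticity, translation invariance or bound on the number of cookies is assumed. Multiplying \eqref{abel} by $(1-s)^2$ and letting $s\uparrow1$ shows that the two velocities are ordered in direction $\ell$ whenever both walks obey a law of large numbers with a deterministic limit. By averaging, the same holds for any two random environments that can be coupled so that $\alpha\le\alpha'$. Taking limits in (b) shows that $\mQ^\alpha_x(T_k<T_j)$ is non-decreasing in $\alpha$ and that $\mE^\alpha_x[T_k]$ is non-increasing. For $d=1$, results of this kind go back to \cite{Zern05,HS12}.

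For independent stacks with non-negative drifts, the inequality between the speeds is always strict. Speeds in random environments refer to the averaged law.

\begin{THM}[Strict monotonicity for multi-excited random walk]
\label{thm:strict}
Let $d\ge2$ and $(\mu_0,\mu_1)=(p_0,p_1)$. Suppose that the pairs of stacks $(\alpha(x,\cdot),\alpha'(x,\cdot))$, $x\in\Z^d$, are i.i.d., that $\alpha\le\alpha'$, and that $\alpha(0,\cdot)\ne\alpha'(0,\cdot)$ with positive probability. Then $n^{-1}\omega_n\cdot e_1$ converges almost surely to a constant $\theta$ in the environment $\alpha$, and to a constant $\theta'>\theta$ in the environment $\alpha'$.
\end{THM}

For once-excited walks, the comparison principle itself yields a law of large numbers.

\begin{COR}[Once-excited walks with arbitrary steps]
\label{cor:once}
Let $d\ge1$ and $m_0\ne m_1$, and let every stack equal $(\beta_1,\beta_2,\beta_2,\dots)$, where $\beta_1,\beta_2\in[0,1]$. Then $n^{-1}\omega_n$ converges in $L^1$ to $m_0+\gamma\,(m_1-m_0)$, where the constant $\gamma=\gamma(\beta_1,\beta_2)$ is non-decreasing in each argument.
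\end{COR}

With $(\mu_0,\mu_1)=(p_{-1},p_1)$ this includes the walk that is ``excited against the tide''. It gives the monotonicity in both parameters conjectured by Holmes \cite{Hol12} for all $d\ge2$, with the velocity understood as an $L^1$ limit.

Two features of Theorem \ref{thm:comparison} cannot simply be dropped. First, the step laws lie on a segment. Holmes and Salisbury \cite{HS14} proved monotonicity of the velocity for random walk in a two-valued i.i.d.\ environment, and showed that it can fail for three values. Second, \eqref{abel} need not hold term by term. Take $d=1$, $\mu_0=\delta_{-1}$ and $\mu_1=\delta_1$. Let $\alpha'$ equal $1$ except that $\alpha'(2,1)=\alpha'(1,2)=0$, and let $\alpha$ agree with $\alpha'$ except that $\alpha(0,1)=0$. The walk in $\alpha'$ begins $0,1,2,1,0$, while the walk in $\alpha$ begins $0,-1,0,1,2$. We also do not decide whether $\theta(\beta,d)/\beta$ is monotone, a stronger property that would follow from the sufficient condition noted in \cite{HH10}.

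\section{An overview of the proof and the representation}
\label{sec-overview}

Fix $s\in(0,1)$, a set $B\subset\Z^d$ (possibly empty) and a function $f:\Z^d\to\R$ of at most linear growth. We kill the walk with probability $1-s$ before each step, and we also kill it at the first time $\sigma_B$ that it is in $B$. The site at which it is killed is its \emph{exit point}. The expected value of $f$ at the exit point is
\begin{equation}
\label{udef}
u_\alpha(x)=(1-s)\sum_{m\ge0}s^m\,\mE^\alpha_x[f(\omega_{m\wedge\sigma_B})].
\end{equation}
The $m$th expectation is a polynomial in finitely many cookies, and is $O(1+|x|+m)$ uniformly in $\alpha$. Hence $u_\alpha(x)$ is continuous under pointwise convergence of $\alpha$.

An environment is \emph{static at $x$} if $\alpha(x,i)$ does not depend on $i$. An environment that is static at every site is identified with a function $a:\Z^d\to[0,1]$. The walk is then a Markov chain, with transition operator $P_ag(x)=\sum_e\mu_{a(x)}(e)g(x+e)$. In particular $P_0$ and $P_1$ are the transition operators of the random walks with step laws $\mu_0$ and $\mu_1$. Define
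\[
\nabla=P_1-P_0,\qquad w_\alpha=\nabla u_\alpha .
\]
Thus $w_\alpha(x)$ is the gain from leaving $x$ with law $\mu_1$ rather than $\mu_0$, when the environment that remains is $\alpha$.

\paragraph{Strategy of the proof.}
The derivative of $u_\alpha$ with respect to the cookies is a non-negative combination of values of $w$, taken in the environments that the walk leaves behind (Section \ref{sec-diff}). So the comparison principle follows if $w_\alpha\ge0$ off $B$ for \emph{every} $\alpha$. For static environments, and the relevant $B$ and $f$, this is a non-crossing property of Markov chains (Section \ref{sec-w}). Proposition \ref{prp:mixture} below carries it over to all cookie environments. For strict monotonicity it is then enough to bound $w$ from below at a positive fraction of the steps. This is done in Section \ref{sec-proof}, using a renewal estimate from Section \ref{sec-history}.

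\paragraph{The representation.}
The point of the next result is that the mixing law does not depend on the starting point. Any linear inequality between the values of $u$ at different sites therefore passes from Markov chains to cookie walks. This distinguishes it from Kalikow's auxiliary chain \cite{Kal81}, which also reproduces an exit law but depends on the starting point.

\begin{PRP}[Mixture representation]
\label{prp:mixture}
Suppose that $\alpha$ is static outside a finite set. Then there is a random static environment $a$, taking countably many values and with a law that depends only on $\alpha$, $s$, $B$, $\mu_0$ and $\mu_1$, such that
\begin{equation}
\label{mixture}
u_\alpha(x)=\mathbf E[u_a(x)]\qquad\text{for all }x\in\Z^d .
\end{equation}
\end{PRP}

The proof uses the cycle popping of Wilson \cite{Wil96,PW98}, which is closely related to the stack construction of Diaconis and Fulton \cite{DF91}. Wilson's algorithm uses identically distributed arrows at each site. We apply it to arrows whose law depends on their depth in the stack, and condition on the number of arrows popped. (For a different use of spanning forests in the study of walks with memory, see \cite{CGLL21}.)

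Let $F$ be a finite set and $\partial$ a countable set disjoint from $F$. Suppose that each $x\in F$ carries a sequence of \emph{arrows} $\xi(x,1),\xi(x,2),\ldots\in F\cup\partial$, at least one of which is in $\partial$. For $n\in\Z_+^F$ define $\xi_n:F\to F\cup\partial$ by $\xi_n(x)=\xi(x,n(x)+1)$. A \emph{cycle} of $\xi_n$ is a periodic orbit $C\subset F$, possibly a fixed point. To \emph{pop} it is to replace $n$ by $n+I_C$, where $I$ denotes an indicator. We call $n$ \emph{reachable} if it can be obtained from $0$ by finitely many pops. If $\xi_n$ has no cycle we call it \emph{acyclic}. In that case, iterating $\xi_n$ from $x\in F$ leads to a point of $\partial$, the \emph{root} of $x$. The following deterministic lemma is due to Wilson, and we include its proof for completeness.

\begin{LEM}[Cycle popping]
\label{lem:pop}
There is exactly one reachable $N\in\Z_+^F$ for which $\xi_N$ is acyclic. For each $x\in F$, the walk that starts at $x$, and jumps to $\xi(y,i)$ on its $i$th visit to $y$, enters $\partial$ at the root of $x$ in $\xi_N$.
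\end{LEM}

\begin{proof}
An arrow in $\partial$ is never popped, so every sequence of pops is finite. Thus there is a reachable $N$ with $\xi_N$ acyclic. Suppose that popping $C_1,\dots,C_k$ leads from some $n$ to $N$, and that $C$ is a cycle of $\xi_n$. Some $C_j$ meets $C$, since otherwise $C$ would be a cycle of $\xi_N$. For the first such $j$, the sets $C$ and $C_j$ are intersecting cycles of the same map, so $C_j=C$. As $C$ is disjoint from $C_1,\dots,C_{j-1}$, it can be popped before them. Hence $N$ can be obtained from $n+I_C$. By induction $N$ can be obtained from every reachable vector, which proves uniqueness.

Now run the walk from $x$. We claim that while it is in $F$, there are a reachable $n$ and distinct sites $x=y_0,y_1,\dots,y_r$ with the following properties. The walk is at $y_r$; we have $\xi_n(y_j)=y_{j+1}$ for $j<r$; and the number of arrows used at $y$ is $n(y)+I_{\{y_0,\dots,y_{r-1}\}}(y)$. This holds at the start. The next jump is to $\xi_n(y_r)$. If this is one of the $y_j$, we pop the cycle $\{y_j,\dots,y_r\}$ and shorten the path to $y_0,\dots,y_j$. Otherwise we extend the path. This proves the claim.

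The walk enters $\partial$ in finite time, because $F$ is finite and each site has an arrow in $\partial$. At that time we have a path of $\xi_n$ from $x$ to the point of entry. No site of this path belongs to a cycle, so the path is unaffected by the pops that lead from $n$ to $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:mixture}]
Cookies in $B$ are never used, so we may assume that $\alpha$ is static outside a finite set $F$ disjoint from $B$. Let $\partial$ be a separate copy of $\Z^d$, in which we record exit points.

For $x\in F$ and $i\ge1$, consider the killed walk from $x$ whose first step, if it takes one, has law $\mu_{\alpha(x,i)}$. Let it continue in the static environment outside $F$ until it is killed or steps onto a site of $F$. Let $q_{x,i}$ be the law of the outcome on $F\cup\partial$. Note that $q_{x,i}(\partial)\ge1-s$. Choose independent arrows $\xi(x,i)$ with laws $q_{x,i}$. Almost surely Lemma \ref{lem:pop} applies, and the walk in that lemma has the law of the killed cookie walk observed on $F$. So the exit point from $x\in F$ has the law of the root of $x$ in $\xi_N$.

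By the uniqueness in Lemma \ref{lem:pop}, for each $n\in\Z_+^F$,
\[
\{N=n\}=\{n\text{ is reachable}\}\cap\{\xi_n\text{ is acyclic}\}.
\]
The first event on the right depends only on the arrows $\xi(y,i)$ with $i\le n(y)$, and is therefore independent of $\xi_n$. Hence, given $N=n$, the law of $\xi_N$ is
\begin{equation}
\label{forest}
\nu_n=\Big(\bigotimes_{y\in F}q_{y,n(y)+1}\Big)\big(\,\cdot\mid\text{acyclic}\big).
\end{equation}

Let $a^n$ be the static environment that equals $\alpha(y,n(y)+1)$ at $y\in F$ and agrees with $\alpha$ outside $F$. Apply the same reasoning to $a^n$ in place of $\alpha$. All arrows at $y$ now have law $q_{y,n(y)+1}$, so the final acyclic map has law $\nu_n$, however many arrows were popped. Thus the root of $x$ under $\nu_n$ has the law of the exit point from $x$ in the environment $a^n$. It follows that
\[
u_\alpha(x)=\sum_n\mathbf P(N=n)\,u_{a^n}(x),\qquad x\in F,
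\]
which is \eqref{mixture} on $F$, with $a=a^N$. For $x\notin F$, run the walk until it is killed or enters $F$. This part of the path has the same law in $\alpha$ and in every $a^n$, and it leaves these environments unchanged. So \eqref{mixture} holds at $x$ as well.
\end{proof}

\section{Bounds on $w$}
\label{sec-w}

The two parts of Theorem \ref{thm:comparison} correspond to the following choices.
\begin{enumerate}
\item[(A)] $B=\varnothing$ and $f(x)=x\cdot\ell$, where $(m_1-m_0)\cdot\ell\ge0$.
\item[(B)] $(\mu_0,\mu_1)=(p_{-1},p_1)$, $B=\{x:x\cdot e_1\le j\text{ or }x\cdot e_1\ge k\}$ and $f(x)=I_{\{x\cdot e_1\ge k\}}$.
\end{enumerate}
In case (B) we have $u_\alpha(x)=\mE^\alpha_x[s^{T_k};T_k<T_j]$ for $j\le x\cdot e_1\le k$.

\begin{PRP}[Positivity and a Harnack inequality]
\label{prp:w}
In cases (A) and (B), $w_\alpha(x)\ge0$ for every cookie environment $\alpha$ and every $x\notin B$. In case (A) we also have
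\begin{equation}
\label{harnack}
w_\alpha(x)\ge s\,\min\{\mu_0(e),\mu_1(e)\}\,w_\alpha(x+e)\qquad\text{for all }x,e\in\Z^d .
\end{equation}
\end{PRP}

We begin with Markov chains. The argument in case (A) is an operator counterpart of the non-crossing coupling used in \cite{HS14} for two-valued environments.

\begin{LEM}[Static environments]
\label{lem:static}
The conclusions of Proposition \ref{prp:w} hold for every static environment $a$.
\end{LEM}

\begin{proof}
In case (A), define the positivity-preserving operator
\[
Q_ah=P_0\big((1-a)h\big)+P_1(ah),\qquad\text{that is,}\qquad Q_ah(x)=\sum_e\mu_{a(x+e)}(e)\,h(x+e).
\]
We have $P_ag=P_0g+a\nabla g$, and $\nabla$ commutes with $P_0$ because both are convolutions. Therefore
\[
\nabla P_ag=P_0\nabla g+(P_1-P_0)(a\nabla g)=Q_a\nabla g .
\]
Since $u_a=(1-s)\sum_ms^mP_a^mf$ and $\nabla f=(m_1-m_0)\cdot\ell\ge0$, it follows that
\[
w_a=(1-s)\sum_{m\ge0}s^mQ_a^m\nabla f\ge0 .
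\]
This formula also gives $w_a\ge sQ_aw_a$, which implies \eqref{harnack}.

In case (B), $w_a(x)=(u_a(x+e_1)-u_a(x-e_1))/d$. Couple the Markov chains from $x+e_1$ and $x-e_1$ as follows. At each step they choose the same uniformly distributed coordinate axis. If it is not the first axis, they take the same step. If it is the first axis, each moves along it according to its own transition probabilities. Once they meet, they move together. Their difference is then an even multiple of $e_1$ that changes by $0$ or $\pm2e_1$ at each step, so it stays in $\{0,2e_1,4e_1,\dots\}$. Thus the chain from $x+e_1$ reaches level $k$ no later, and level $j$ no earlier, than the other. This gives $w_a(x)\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:w}]
If $\alpha$ is static outside a finite set, then $w_\alpha=\mathbf E[w_a]$ by Proposition \ref{prp:mixture}, and Lemma \ref{lem:static} gives both inequalities. A general $\alpha$ is a pointwise limit of such environments, obtained by setting the cookies outside a growing box to zero. The inequalities pass to the limit by the continuity of \eqref{udef}.
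\end{proof}

\section{The differentiation step}
\label{sec-diff}

Given environments $\alpha\le\alpha'$, put $\Delta=\alpha'-\alpha$ and $\alpha^t=\alpha+t\Delta$ for $t\in[0,1]$. Let $\Delta_n=\Delta(\omega_n,L_n(\omega_n)+1)$ be the increment of the cookie eaten at time $n$.

\begin{LEM}[Formula for the derivative]
\label{lem:deriv}
The function $t\mapsto u_{\alpha^t}(x)$ is continuously differentiable on $[0,1]$, and
\begin{equation}
\label{deriv}
\frac{d}{dt}u_{\alpha^t}(x)=\sum_{n\ge0}s^{n+1}\,\mE^{\alpha^t}_x\Big[I_{\{n<\sigma_B\}}\,\Delta_n\,w_{\alpha^t_{n+1}}(\omega_n)\Big].
\end{equation}
\end{LEM}

\begin{proof}
Let $h_{\alpha,m}(x)=\mE^\alpha_x[f(\omega_{m\wedge\sigma_B})]$. This is a finite sum, over stopped paths, of a value of $f$ times a product of step probabilities. In the environment $\alpha^t$, the $t$-derivative of the factor for the step taken at time $n$ is $\Delta_n\,(\mu_1-\mu_0)(\omega_{n+1}-\omega_n)$. The later factors are those of a walk from $\omega_{n+1}$ in the environment $\alpha^t_{n+1}$, and this environment does not depend on $\omega_{n+1}$. The product rule therefore gives
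\[
\frac{d}{dt}h_{\alpha^t,m}(x)=\sum_{n=0}^{m-1}\mE^{\alpha^t}_x\Big[I_{\{n<\sigma_B\}}\,\Delta_n\,\nabla h_{\alpha^t_{n+1},\,m-n-1}(\omega_n)\Big].
\]
Each integrand is $O(1+|x|+m)$, uniformly in $t$. So we may differentiate \eqref{udef} term by term and exchange the sums over $m$ and $n$. Since $\sum_{m>n}(1-s)s^mh_{\alpha,m-n-1}=s^{n+1}u_\alpha$ for every $\alpha$, this gives \eqref{deriv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
In cases (A) and (B), every term of \eqref{deriv} is non-negative by Proposition \ref{prp:w}. Hence $u_\alpha(x)\le u_{\alpha'}(x)$, which is (a) in case (A) and (b) in case (B).
\end{proof}

Together with the law of large numbers of \cite{BR07}, this already shows that $\theta(\beta,d)$ is non-decreasing in $\beta$ for every $d\ge2$.

\begin{proof}[Proof of Corollary \ref{cor:once}]
Consider case (A) with $(m_1-m_0)\cdot\ell=1$. For any environment $\alpha$, the process
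\begin{equation}
\label{mart}
\omega_n-nm_0-(m_1-m_0)\sum_{j<n}A_j
\end{equation}
is a martingale with bounded increments. Consequently
\[
u_\alpha(x)=x\cdot\ell+\frac{s}{1-s}\big(m_0\cdot\ell+g_\alpha(x)\big),\qquad\text{where}\quad g_\alpha(x)=(1-s)\sum_{n\ge0}s^n\mE^\alpha_x[A_n]\in[0,1].
\]
By Theorem \ref{thm:comparison}, $g_\alpha(x)$ is non-decreasing in $\alpha$.

Now let $\alpha$ be as in the corollary. Then $\gamma_s=g_\alpha(x)$ does not depend on $x$, and is non-decreasing in $\beta_1$ and $\beta_2$. Put $\bar A_n=n^{-1}\sum_{j<n}A_j$. By \eqref{mart}, it suffices to show that $\gamma_s$ has a limit $\gamma$ as $s\uparrow1$ and that $\bar A_n\to\gamma$ in $L^1$. Exchanging $\mu_0$ and $\mu_1$ replaces $\alpha$ by $1-\alpha$, so we may assume that $\beta_1\ge\beta_2$.

In this case $\alpha_n\le\alpha$, so $G_n=g_{\alpha_n}(\omega_n)$ satisfies $G_n\le\gamma_s$. The Markov property gives $G_n=(1-s)A_n+s\mE^\alpha_x[G_{n+1}\mid\mc F_n]$. Hence
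\[
(1-s)\sum_{j<n}(A_j-G_j)=s(G_0-G_n)+s\sum_{j<n}\big(G_{j+1}-\mE^\alpha_x[G_{j+1}\mid\mc F_j]\big)=o(n)\qquad\text{a.s.}
\]
Thus $\limsup_n\bar A_n\le\gamma$ almost surely, where $\gamma=\inf_s\gamma_s$. By bounded convergence $\mE^\alpha_x[(\bar A_n-\gamma)^+]\to0$. Since $\gamma_s=(1-s)^2\sum_{n\ge1}ns^{n-1}\mE^\alpha_x[\bar A_n]$, it follows that $\limsup_{s\uparrow1}\gamma_s\le\gamma$, and so $\gamma_s\to\gamma$. By the Hardy--Littlewood Tauberian theorem, Abel convergence of a non-negative sequence implies Ces\`aro convergence, so $\mE^\alpha_x[\bar A_n]\to\gamma$. Combined with the bound on the positive part, this gives $\bar A_n\to\gamma$ in $L^1$.
\end{proof}

\section{Bound on the effect of the history}
\label{sec-history}

From now on $d\ge2$, $(\mu_0,\mu_1)=(p_0,p_1)$ and $Y_n=\omega_n\cdot e_1$. In this section we fix a law $\lambda$ on stacks, an index $i_0$ and $\eps>0$ such that the $i_0$th cookie has mean at least $\eps$ under $\lambda$.

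We call $V\subset\Z^d$ \emph{$M$-sparse} if
\[
\#\{x\in V:x\cdot e_1\ge-j\}\le Mj\qquad\text{for all integers }j\ge0 .
\]
In particular, all sites of such a set have negative level. Let $\mP^V$ be the averaged law of the walk from $0$ when the stacks outside $V$ are i.i.d.\ with law $\lambda$, and the stacks in $V$ are fixed and arbitrary. We write $\mP=\mP^\varnothing$. All bounds below are uniform in the $M$-sparse set $V$ and in the stacks on it, and they depend on $\lambda$ only through $i_0$ and $\eps$.

\begin{PRP}[A sparse history has a bounded effect]
\label{prp:history}
There is a constant $\theta=\theta(\lambda)$ such that $Y_n/n\to\theta$ $\mP$-almost surely, and $\theta\ge c_0$ for some $c_0=c_0(d,i_0,\eps)>0$. For each $M$ there is $C_0=C_0(d,i_0,\eps,M)$ such that
\begin{equation}
\label{history}
\big|\mE^V[Y_n]-n\theta\big|\le C_0\qquad\text{for all $n\ge0$ and all $M$-sparse $V$.}
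\end{equation}
\end{PRP}

The proof adapts the renewal arguments of \cite{BR07,MPRV12}. We give the details because we need the uniformity in $V$.

\begin{LEM}[Lower bound on the displacement]
\label{lem:displacement}
For all $M,r>0$ there is $C=C(d,i_0,\eps,M,r)$ such that $\mP^V(Y_n\le n^{2/3})\le Cn^{-r}$ for all $n\ge1$ and all $M$-sparse $V$.
\end{LEM}

\begin{proof}
Call an event \emph{likely} if the probability of its complement is $O(n^{-r})$ for every $r$, with the stated uniformity.

We first bound the local times. In any environment, the cookie walk from $0$ can be built from a simple random walk $S$ by turning a step $-e_1$ at time $j$ into a step $e_1$ with probability $A_j$, as in \cite{BW03}. Then $\omega_j-S_j$ is a non-negative multiple of $e_1$. So $\omega_j=0$ is possible only when $S_j$ is on the half-line $\{0,-e_1,-2e_1,\dots\}$. For $d=2$, the probability that $S$ avoids this half-line at times $1,\dots,n$ is asymptotic to a positive constant times $n^{-1/4}$ \cite{BMS02}. For general $d$ it is therefore at least $cn^{-1/4}$, with $c=c(d)>0$: project onto the first two coordinates and require the first step to be in one of them. By the strong Markov property of $(\alpha_j,\omega_j)$, for each $j<n$ the probability of at least $m$ returns to $\omega_j$ between times $j$ and $n$ is at most $(1-cn^{-1/4})^m$. Hence it is likely that no site is visited more than $n^{0.3}$ times before time $n$.

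Next, write $Y_j=\mc M_j+d^{-1}\sum_{i<j}A_i$, where $\mc M$ is a martingale with bounded increments given the environment. By Azuma's inequality it is likely that $\max_{j\le n}|\mc M_j|\le n^{0.6}$. On this event the walk stays at levels at least $-n^{0.6}$ up to time $n$, and so visits at most $Mn^{0.6}$ sites of $V$. Let $t_1<t_2<\cdots$ be the times of first visits to sites outside $V$. By the bound on the local times, it is likely that at least $n^{0.7}/2$ of these times are at most $n-2i_0$.

Finally, let $\mc G_j$ be generated by $\omega_0,\dots,\omega_j$ and the stacks at $\omega_0,\dots,\omega_{j-1}$. For $m\ge1$ put $\rho_m=t_{2i_0m}$ and $Z_m=\sum_{j=0}^{2i_0-1}A_{\rho_m+j}$, with $Z_m=1$ if $\rho_m=\infty$. The $Z_m$ involve disjoint time intervals, and $Z_m$ is $\mc G_{\rho_{m+1}}$-measurable and lies in $[0,2i_0]$. Given $\mc G_{\rho_m}$, the stack at $\omega_{\rho_m}$ has law $\lambda$. Whatever the environment, the next $2(i_0-1)$ steps are $e_2,-e_2,\dots,e_2,-e_2$ with probability $(2d)^{-2(i_0-1)}$, and the walk then eats the $i_0$th cookie of that stack. Thus $\mE^V[Z_m\mid\mc G_{\rho_m}]\ge\eps(2d)^{-2i_0}$. By Azuma's inequality, it is likely that the sum of the $Z_m$ over $m\le n^{0.7}/(4i_0)$ is at least $c'n^{0.7}$, where $c'=c'(d,i_0,\eps)>0$.

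On the intersection of these likely events, $Y_n\ge c'n^{0.7}/d-n^{0.6}$, which exceeds $n^{2/3}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:history}]
By Lemma \ref{lem:displacement}, $Y_n\to\infty$ $\mP^V$-almost surely. Let $D=\inf\{n:Y_n<0\}$. With $\mP$-probability at least $(2d)^{-m}$, the first $m$ steps equal $e_1$. The sites left behind then form a $1$-sparse set as seen from $me_1$, and more than $m$ further steps are needed to reach level $-1$. Choosing $m$ large in terms of $d,i_0,\eps$, we obtain from Lemma \ref{lem:displacement} that
\begin{equation}
\label{escape}
\mP(D=\infty)\ge(2d)^{-m}\Big(1-C\sum_{n>m}n^{-2}\Big)\ge\tfrac12(2d)^{-m}.
\end{equation}
Also $\mP(D=n)\le\mP(Y_n<0)$, so $\mE[D^r;D<\infty]$ is uniformly bounded for each $r\ge1$.

Call $k\ge0$ a \emph{renewal level} if $Y_n\ge k$ for all $n\ge T_k$. Let $k_1<k_2<\cdots$ be the renewal levels, and put $\tau_j=T_{k_j}$. At time $T_k$ no stack at level $k$ or above has been used, and none of these stacks lies in $V$. So the path from time $T_k$ until it first drops below level $k$ is independent of the past, and after translation it has the law of $(\omega_n)_{n\le D}$ under $\mP$.

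As in \cite{SZ99}, we find $k_1$ by successive attempts. We first try level $0$. If the walk drops below the level being tried, we next try the lowest level above it that has not yet been reached. A failed attempt that lasts $n$ steps raises the level by at most $n$. By Minkowski's inequality,
\[
\mE^V[k_1^r]^{1/r}\le\sum_{j\ge0}\Big(\mP(D<\infty)^j\,\mE[D^r;D<\infty]\Big)^{1/r},
\]
which is uniformly bounded by \eqref{escape}. The same bound holds for the distance from any fixed level $k\ge0$ to the first renewal level at or above $k$. In particular all $k_j$ are finite, and $k_2$ has uniformly bounded moments under $\mP(\,\cdot\mid D=\infty)$.

If $k$ is a renewal level, then the path up to time $T_k$ determines which lower levels are renewal levels. Decomposing according to this path gives the usual renewal property. Under $\mP^V$, the pairs $(k_{j+1}-k_j,\tau_{j+1}-\tau_j)$, $j\ge1$, are i.i.d.\ and independent of $(k_1,\tau_1)$. Their common law is that of $(k_2,\tau_2)$ under $\mP(\,\cdot\mid D=\infty)$, which does not depend on $V$. Since $Y_n<k_j$ for $n<\tau_j$,
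\[
\{\tau_j>n\}\subset\{k_j>n^{2/3}\}\cup\{Y_n\le n^{2/3}\}.
\]
Together with Lemma \ref{lem:displacement} and \eqref{escape}, this gives uniform bounds on $\mE^V[\tau_1]$ and $\mE[(\tau_2-\tau_1)^2]$. The strong law of large numbers now shows that almost surely
\[
\frac{Y_n}{n}\to\theta=\frac{\mE[k_2-k_1]}{\mE[\tau_2-\tau_1]}\ge\frac1{\mE[\tau_2-\tau_1]}\ge c_0 .
\]

To prove \eqref{history}, let $J=\min\{j:\tau_j\ge n\}$, which is at most $n+1$. The sequence $k_j-\theta\tau_j$ has centred i.i.d.\ increments, so optional stopping gives
\[
\big|\mE^V[k_J-\theta\tau_J]\big|=\big|\mE^V[k_1-\theta\tau_1]\big|\le\mE^V[\tau_1].
\]
Moreover $Y_n-\theta n$ differs from $k_J-\theta\tau_J$ by at most $2(\tau_J-n)$. Summing over the possible values $n-i$ of the last renewal time before $n$, we find
\[
\mE^V[\tau_J-n]\le\mE^V[\tau_1]+\sum_{i\ge1}\mE[(\tau_2-\tau_1-i)^+]\le\mE^V[\tau_1]+\mE[(\tau_2-\tau_1)^2].
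\]
These bounds give \eqref{history}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:strict}}
\label{sec-proof}

Let $\alpha,\alpha'$ be as in Theorem \ref{thm:strict}, and define $\Delta$ and $\alpha^t$ as in Section \ref{sec-diff}. Choose $i_0$ such that $\delta=\mE[\Delta(0,i_0)]>0$, and $\eps>0$ such that $\mE[\alpha'(0,i_0)]\ge2\eps$. The speed $\theta_t$ in the environment $\alpha^t$ exists for every $t\in[0,1]$. Indeed, either Proposition \ref{prp:history} applies, or all cookies vanish and the walk is a simple random walk. We shall prove that
\begin{equation}
\label{goal}
\theta_1-\theta_0\ge c\,\delta,\qquad\text{where }c=c(d,i_0,\eps)>0 .
\end{equation}
This gives Theorem \ref{thm:strict}. Applied to the stacks $(\beta,0,0,\dots)$ and $(\beta',0,0,\dots)$, with $i_0=1$ and $\delta=\beta'-\beta$, it gives both assertions of Theorem \ref{thm:main}.

We work in case (A) with $\ell=e_1$, so that $w_\alpha(x)=(u_\alpha(x+e_1)-u_\alpha(x-e_1))/(2d)$. Let $\mE_t$ denote expectation over $(\alpha,\alpha')$ and over the walk from $0$ in $\alpha^t$, and define
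\begin{equation}
\label{Phi}
\Phi_s(t)=(1-s)\,\mE_t\Big[\sum_{n\ge0}s^{n+1}\Delta_n\,w_{\alpha^t_{n+1}}(\omega_n)\Big].
\end{equation}
Every term of this sum is non-negative by Proposition \ref{prp:w}. Since $\mE_t[Y_n]/n\to\theta_t$, we have $(1-s)\mE[u_{\alpha^t}(0)]\to\theta_t$ as $s\uparrow1$. So Lemma \ref{lem:deriv} gives
\[
\theta_1-\theta_0=\lim_{s\uparrow1}\int_0^1\Phi_s(t)\,dt .
\]
By Fatou's lemma, \eqref{goal} follows once we show that
\begin{equation}
\label{goal2}
\liminf_{s\uparrow1}\Phi_s(t)\ge2c\,\delta\qquad\text{for every }t\in[\tfrac12,1].
\end{equation}
Fix such a $t$, and let $s\ge\frac12$. We have $\mE[\alpha^t(0,i_0)]\ge\eps$, so Proposition \ref{prp:history} gives $c_0\le\theta_t\le1$. Put $M=\lceil4/c_0\rceil\ge4$, and let $C_0$ be the corresponding constant in \eqref{history}.

\paragraph{Good levels.}
Call a level $k\ge1$ \emph{good} if $T_k-T_{k-j}\le Mj$ for all $0\le j\le k$. Equivalently, the sequence $(Mj-T_j)_{j\ge0}$ equals its running maximum at $j=k$. This running maximum starts at $0$, and it increases only at good levels, by at most $M$ each time. Hence at least $L-T_L/M$ of the levels $1,\dots,L$ are good.

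Almost surely $T_L/L\to1/\theta_t\le M/4$. So for large $L$ the event $\{T_L\le ML/2\}$ has probability at least $\frac12$. On this event at least $L/2$ good levels are reached by time $ML$. Taking $L=\lfloor1/(1-s)\rfloor$, we obtain
\begin{equation}
\label{good}
\liminf_{s\uparrow1}\,(1-s)\sum_{k\ge1}\mE_t[s^{T_k};\,k\text{ is good}]\ge\tfrac14e^{-M}.
\end{equation}

\paragraph{The gain at a good level.}
Let $E_k$ be the event that $k$ is good and that the $2(i_0-1)$ steps after time $T_k$ are $e_2,-e_2,\dots,e_2,-e_2$. Put $n_k=T_k+2(i_0-1)$ and $z=\omega_{T_k}$. On $E_k$, time $n_k$ is the $i_0$th visit to $z$, so $\Delta_{n_k}=\Delta(z,i_0)$.

Let $V=\{\omega_0,\dots,\omega_{n_k}\}$, and let $\mc H_k$ be generated by the path up to time $n_k$ and the pairs of stacks at the sites of $V$. Write $\eta=\alpha^t_{n_k+1}$. Given $\mc H_k$, the stacks of $\eta$ are known on $V$, and outside $V$ they are i.i.d.\ with the law of $\alpha^t(0,\cdot)$.

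On $E_k$, the set $V$ has no sites above level $k$. For each $j\ge0$, the number of its sites at levels $k-j$ and above is at most $T_k-T_{(k-j)\vee0}+2\le Mj+2$. Therefore $V-(z+re_1)$ is $M$-sparse for every integer $r\ge1$. By \eqref{udef} and \eqref{history}, on $E_k$,
\begin{equation}
\label{ahead}
\Big|\mE_t[u_\eta(z+re_1)\mid\mc H_k]-(k+r)-\frac{s\,\theta_t}{1-s}\Big|\le C_0\qquad\text{for all }r\ge1 .
\end{equation}

Let $K=\lceil C_0\rceil+1$. The Harnack inequality \eqref{harnack} gives $w_\eta(x+e_1)\le4d\,w_\eta(x)$ for all $x$. Hence
\[
u_\eta(z+(2K+1)e_1)-u_\eta(z+e_1)=2d\sum_{r=1}^Kw_\eta(z+2re_1)\le2dK(4d)^{2K}\,w_\eta(z).
\]
By \eqref{ahead}, on $E_k$ the conditional expectation of the left-hand side is at least $2K-2C_0\ge2$. Thus
\begin{equation}
\label{gain}
\mE_t[w_\eta(z)\mid\mc H_k]\ge c_1\quad\text{on }E_k,\qquad\text{where }c_1=\frac1{dK(4d)^{2K}} .
\end{equation}

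\paragraph{Conclusion.}
On $E_k$ the walk is at level $k$ at time $n_k$. So the times $n_k$ for which $E_k$ occurs are distinct. Keeping only these terms in \eqref{Phi} and using \eqref{gain}, we get
\begin{align*}
\Phi_s(t)&\ge c_1(1-s)\sum_{k\ge1}\mE_t\big[s^{n_k+1}\Delta(\omega_{T_k},i_0);\,E_k\big]\\
&=c_1\,\delta\,s\Big(\frac{s}{2d}\Big)^{2(i_0-1)}(1-s)\sum_{k\ge1}\mE_t[s^{T_k};\,k\text{ is good}].
\end{align*}
The equality holds because the pair of stacks at $\omega_{T_k}$ is independent of the path up to time $T_k$, and each of the steps $\pm e_2$ has probability $1/(2d)$ in every environment. The constants $c_1$ and $M$ depend only on $d$, $i_0$ and $\eps$. So \eqref{good} gives \eqref{goal2}, and both theorems follow.
\qed

\begin{thebibliography}{99}

\bibitem{BW03}
I.~Benjamini and D.~B. Wilson.
Excited random walk.
{\em Electron. Comm. Probab.}, {\bf 8}:86--92, (2003).

\bibitem{BR07}
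J.~B\'erard and A.~Ram\'irez.
Central limit theorem for the excited random walk in dimension $d\ge2$.
{\em Electron. Comm. Probab.}, {\bf 12}:303--314, (2007).

\bibitem{BMS02}
M.~Bousquet-M\'elou and G.~Schaeffer.
Walks on the slit plane.
{\em Probab. Theory Relat. Fields}, {\bf 124}:305--344, (2002).

\bibitem{CGLL21}
S.~H. Chan, L.~Greco, L.~Levine and P.~Li.
Random walks with local memory.
arXiv:1809.04710, (2018).

\bibitem{DF91}
P.~Diaconis and W.~Fulton.
A growth model, a game, an algebra, Lagrange inversion, and characteristic classes.
{\em Rend. Sem. Mat. Univ. Politec. Torino}, {\bf 49}:95--119, (1991).

\bibitem{HH10}
R.~van~der Hofstad and M.~Holmes.
Monotonicity for excited random walk in high dimensions.
{\em Probab. Theory Relat. Fields}, {\bf 147}:333--348, (2010). arXiv:0803.1881.

\bibitem{Hol12}
M.~Holmes.
Excited against the tide: a random walk with competing drifts.
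{\em Ann. Inst. H. Poincar\'e Probab. Statist.}, {\bf 48}:745--773, (2012). Preprint version arXiv:0901.4393.

\bibitem{Hol15}
M.~Holmes.
On strict monotonicity of the speed for excited random walks in one dimension.
arXiv:1502.07006, (2015).

\bibitem{HS12}
M.~Holmes and T.~S. Salisbury.
A combinatorial result with applications to self-interacting random walks.
{\em J. Combin. Theory Ser. A}, {\bf 119}:460--475, (2012).

\bibitem{HS14}
M.~Holmes and T.~S. Salisbury.
Random walks in degenerate random environments.
{\em Canad. J. Math.}, {\bf 66}:1050--1077, (2014).

\bibitem{HSun12}
M.~Holmes and R.~Sun.
A monotonicity property for random walk in a partially random environment.
{\em Stochastic Process. Appl.}, {\bf 122}:1369--1396, (2012).

\bibitem{Kal81}
S.~A. Kalikow.
Generalized random walk in a random environment.
{\em Ann. Probab.}, {\bf 9}:753--768, (1981).

\bibitem{KZ13}
E.~Kosygina and M.~P.~W. Zerner.
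Excited random walks: results, methods, open problems.
{\em Bull. Inst. Math. Acad. Sin. (N.S.)}, {\bf 8}:105--157, (2013).

\bibitem{Kozm03}
G.~Kozma.
Excited random walk in three dimensions has positive speed.
arXiv:math/0310305, (2003).

\bibitem{Kozm05}
G.~Kozma.
Excited random walk in two dimensions has linear speed.
arXiv:math/0512535, (2005).

\bibitem{MPRV12}
M.~Menshikov, S.~Popov, A.~F. Ram\'irez and M.~Vachkovskaia.
On a general many-dimensional excited random walk.
{\em Ann. Probab.}, {\bf 40}:2106--2130, (2012).

\bibitem{Pet13}
J.~Peterson.
Strict monotonicity properties in one-dimensional excited random walks.
{\em Markov Process. Related Fields}, {\bf 19}:721--734, (2013).

\bibitem{Pha15}
C.-D. Pham.
Monotonicity and regularity of the speed for excited random walks in higher dimensions.
{\em Electron. J. Probab.}, {\bf 20}, no.~72, (2015).

\bibitem{Pha19}
C.-D. Pham.
Some results on regularity and monotonicity of the speed for excited random walks in low dimensions.
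arXiv:1501.04499, (2015).

\bibitem{PW98}
J.~G. Propp and D.~B. Wilson.
How to get a perfectly random sample from a generic Markov chain and generate a random spanning tree of a directed graph.
{\em J. Algorithms}, {\bf 27}:170--217, (1998).

\bibitem{SZ99}
A.-S. Sznitman and M.~Zerner.
A law of large numbers for random walks in random environment.
{\em Ann. Probab.}, {\bf 27}:1851--1869, (1999).

\bibitem{Wil96}
D.~B. Wilson.
Generating random spanning trees more quickly than the cover time.
In {\em Proceedings of the 28th ACM Symposium on Theory of Computing}, 296--303, (1996).

\bibitem{Zern05}
M.~P.~W. Zerner.
Multi-excited random walks on integers.
{\em Probab. Theory Relat. Fields}, {\bf 133}:98--122, (2005).

\end{thebibliography}

\end{document}
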